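\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathcal P}
\newcommand{\Z}{\mathcal Z}
\newcommand{\Kh}{\widehat K}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title{The dimer model on periodic planar graphs:\\ the non-bipartite case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the dimer model with arbitrary positive periodic weights on a planar graph which does not reduce to a bipartite one. We prove that the characteristic polynomial has at most one zero on the unit torus, and that this zero is a real node. This settles a conjecture stated by Kenyon, Sun and Wilson. We then prove that the model has exactly one Gibbs measure, with no assumption of translation invariance. This measure is Pfaffian, and is the limit of the Boltzmann measures for all boundary conditions. As a consequence, a periodic planar Ising model with coupling constants of arbitrary signs has at most two extremal Gibbs measures.
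\end{abstract}

\section{Introduction}

In \cite{BdT}, Boutillier and de Tili\`ere solved the dimer model on one family of non-bipartite graphs: the Fisher graphs of periodic isoradial graphs, with the weights of the critical Ising model. They located the zeros of the characteristic polynomial on the unit torus, and deduced the free energy and the convergence of the toroidal Boltzmann measures. Here we dispense with the Fisher structure, with isoradiality and with any condition on the weights. We also show that the limit is the only Gibbs measure.

Let $G$ be a connected, simple, $\ZZ^2$-periodic plane graph with finite quotient, and let $\nu$ be a positive periodic weight function on its edges. Put $G_n=G/n\ZZ^2$. We assume that $G_1$ has an even number of vertices, which can be achieved by doubling the fundamental domain. A \emph{dimer configuration} is a perfect matching, and its weight is the product of the weights of its edges. Let $\Z_n$ and $\PP_n$ be the partition function and the Boltzmann measure of $G_n$. Let $K$ be a periodic Kasteleyn matrix of $G$, let $\Kh(z,w)$ be its Fourier transform, and let $P=\det\Kh$ be the \emph{characteristic polynomial}; see Section~\ref{sec:K}.

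For a finite set $S$ of vertices, let $o(S)$ be the number of finite components of $G-S$ with an odd number of vertices. We say that $G$ is \emph{tough} if there is $\kappa>0$ such that
\begin{equation}\label{eq:tough}
o(S)\le(1-\kappa)|S|\qquad\text{for every finite }S.
\end{equation}
The weights play no role in this condition. The triangular lattice and the graphs of \cite{BdT} are tough, and Theorem~\ref{thm:dich} below shows that toughness is the appropriate meaning of ``non-bipartite''.

\begin{thm}\label{thm:gibbs}
Let $G$ be tough, with arbitrary positive periodic weights.
\begin{enumerate}
\item The free energy is
\[
-\lim_{n\to\infty}\frac1{n^2}\log\Z_n=-\frac1{2(2\pi i)^2}\iint_{\TT^2}\log P(z,w)\,\frac{dz}z\frac{dw}w .
\]
\item There is exactly one Gibbs measure $\PP$ on the dimer configurations of $G$. It is the weak limit of $\PP_n$, and of the Boltzmann measures on finite regions exhausting $G$, with any boundary conditions. For disjoint edges $e_i=u_iv_i$,
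\begin{equation}\label{eq:pf}
\PP(e_1,\dots,e_m)=\Bigl(\prod_{i=1}^mK_{u_i,v_i}\Bigr)\Pf\bigl((K^{-1})_{v_1,u_1,\dots,v_m,u_m}\bigr),
\end{equation}
where $K^{-1}$ is given by \eqref{eq:Kinv}.
\end{enumerate}
\end{thm}

The proof relies on the following description of the zeros of $P$.

\begin{thm}\label{thm:zeros}
Let $G$ be tough, with arbitrary positive periodic weights. Then $P\ge0$ on $\TT^2$, and $P$ has at most one zero there. If there is one, it is among the points $(\pm1,\pm1)$, the kernel of $\Kh$ at this point has dimension $2$, and the Hessian of $P|_{\TT^2}$ is positive definite.
\end{thm}

Call a dimer configuration \emph{periodic} if it is invariant under some $n\ZZ^2$. A finite set of vertices is \emph{tight} if every periodic configuration has exactly one dimer leaving it. We say that $G$ is \emph{essentially bipartite} if its vertices have a periodic partition into tight sets whose contraction is bipartite. On large tori, the model is then a bipartite dimer model with independent fillings of the tight sets, and belongs to the theory of \cite{KOS,She}.

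\begin{thm}\label{thm:dich}
Suppose that every edge of $G$ belongs to a periodic dimer configuration. If $G$ is not tough, then it is essentially bipartite, and it has several Gibbs measures for every choice of weights.
\end{thm}

Thus, for graphs without useless edges, toughness is necessary and sufficient for uniqueness. Fisher's correspondence gives the following consequence.

\begin{cor}\label{cor:ising}
Consider the Ising model without external field on a periodic plane graph, with periodic real coupling constants of arbitrary signs. It has at most two extremal Gibbs measures. If there are two, they are exchanged by the spin flip.
\end{cor}

These results compare with earlier work as follows.
\begin{enumerate}
\item For Fisher graphs of ferromagnetic Ising models, the zeros of $P$ on $\TT^2$ were determined by Li \cite{Li14} and by Cimasoni and Duminil-Copin \cite{CDC}. There, as in \cite{BdT}, the spectral curve is a Harnack curve. This tool is not available in general; see \cite{dTR,Bos} for recent work on non-bipartite spectral curves. That $P$ has no zero or a single real node on $\TT^2$ is stated as a conjecture by Kenyon, Sun and Wilson \cite[Section 1.2]{KSW}, for connected non-bipartite graphs all of whose edges are used; see also \cite{Cim}. Read literally, it fails for some essentially bipartite graphs (Section~\ref{sec:ex}). Theorems~\ref{thm:zeros} and~\ref{thm:dich} prove it in all other cases, where the finite-size expansion of \cite{KSW} is therefore unconditional.
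\item Explicit Gibbs measures on ferromagnetic Fisher graphs are constructed in \cite{BdT,Li12,BdTR}, and Li \cite[Appendix B]{Li12} proves uniqueness among translation invariant measures in that setting. For the ferromagnet on $\ZZ^2$, Corollary~\ref{cor:ising} is the theorem of Aizenman \cite{Aiz} and Higuchi \cite{Hig}, extended to other lattices in \cite{GH}. These uniqueness proofs use correlation inequalities, which are lacking here. The periodicity theorem of Dobrushin and Shlosman \cite{DS} allows more general interactions, but is restricted to low temperature.
\end{enumerate}

The proofs have three main steps.
\begin{enumerate}
\item If $Kf=0$, then $K_{u,v}f_uf_v$ is a divergence-free flow, which has a primitive $H_f$ on the faces. Such primitives were used by Kenyon and Sheffield \cite{KS} for bipartite graphs and by Smirnov \cite{Smi} for the Ising model. We prove that on a tough graph $H_f$ never attains its supremum, unless $f=0$.
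\item Applied to bounded solutions, this maximum principle gives Theorem~\ref{thm:zeros}. The formulas of Theorem~\ref{thm:gibbs} follow by the method of \cite{CKP,KOS}, and a gluing lemma gives uniqueness among periodic Gibbs measures.
\item Applied to exponentially growing solutions, it bounds the growth of inverse Kasteleyn matrices with arbitrary boundary conditions. The bound forces their limits to be periodic.
\end{enumerate}

\noindent{\bf Outline of the paper}
\begin{description}
\item[Section \ref{sec:tough}:] Examples, gluing of dimer configurations, proof of Theorem~\ref{thm:dich}.
\item[Section \ref{sec:max}:] Kasteleyn operator and maximum principle.
\item[Section \ref{sec:gibbs}:] Proof of Theorem~\ref{thm:gibbs}, assuming Theorem~\ref{thm:zeros} and Proposition~\ref{prop:growth}.
\item[Section \ref{sec:curve}:] Proofs of Theorem~\ref{thm:zeros} and Proposition~\ref{prop:growth}.
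\end{description}

\section{Tough graphs}\label{sec:tough}

We use Tutte's theorem: a locally finite graph has a perfect matching if and only if $o(S)\le|S|$ for every finite $S$ \cite{Tut}. For the theorems of Hall and Birkhoff, and for tight cuts in finite graphs, see \cite{LP}. The letters $c,C$ denote positive constants which may change from line to line.

The faces of $G$ are bounded open discs. We fix a large $a$, and for each $r\ge1$ a cycle $\gamma_r$ of $G$ around the origin, lying strictly between the squares of half-sides $ar$ and $a(r+1)$. Let $\Lambda_r$ be the closed disc bounded by $\gamma_r$. We may assume that $\inte\Lambda_1$ contains a fundamental domain and its neighbors.

\subsection{Examples}\label{sec:ex}

In the triangular lattice, a finite component of $G-S$ has at least six neighbors, and a vertex of $S$ touches at most three components. Hence $o(S)\le|S|/2$.

Suppose next that $G$ is cubic, that each vertex lies on a triangle, and that the dual graph is simple, so that at least three edges leave each nonempty finite set. A finite component of $G-S$ has at least three neighbors: otherwise, adding to it the neighbors which send it two edges or more would give a set left by at most two edges. A vertex of $S$ touches at most two components. Hence $o(S)\le2|S|/3$. This covers the Fisher graphs of \cite{BdT}, whose duals are simple because the faces of an isoradial graph are convex.

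On the other hand, replace each black vertex of the honeycomb lattice by a triangle. The resulting graph is not bipartite and all its edges are used, but the triangles are tight. With unit weights $P=|1\pm z\pm w|^2$ on $\TT^2$, which has two non-real zeros.

\begin{proof}[Proof of Corollary~\ref{cor:ising}, given Theorem~\ref{thm:gibbs}]
By adding vertices, and edges with coupling constant $0$, we may assume that the graph is a simple triangulation. Replace each vertex of its dual by a triangle with unit weights, and give weight $e^{2J_e}$ to the edge dual to $e$. The resulting graph is tough by the second example. The edges dual to pairs of equal spins extend in a unique way to a dimer configuration. This identifies spin configurations modulo the flip with dimer configurations, and sends Gibbs measures to Gibbs measures. So if $\mu^-$ denotes the flip of $\mu$, the measure $\mu+\mu^-$ is the same for all Gibbs measures $\mu$. Distinct extremal Gibbs measures are mutually singular, and the claim follows.
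\end{proof}

\subsection{Gluing dimer configurations}

\begin{lem}\label{lem:glue}
Let $G$ be tough. There is $C_0$ such that the following holds for $L\ge2$ and $L'=L+\lceil C_0\log L\rceil$. Let $M,M'$ be matchings which both cover the vertices of $\Lambda_{L'}\setminus\inte\Lambda_L$. Let $W$ be the set of those vertices which are neither matched by $M$ into $\inte\Lambda_L$, nor matched by $M'$ out of $\Lambda_{L'}$. If $|W|$ is even, then the induced graph $G[W]$ has a perfect matching.
\end{lem}

\begin{proof}
Let $S\subset W$, let $q$ be the number of odd components of $G[W]-S$, and put $s_r=|S\cap\gamma_r|$. Take $L<i\le j<L'$. At most $s_i+1$ components meet $\gamma_i$, and similarly for $\gamma_j$. An odd component inside $\gamma_i$ is joined by $M$ to $S\cap\Lambda_i$. An odd component outside $\gamma_j$ is joined by $M'$ to $S\setminus\inte\Lambda_j$.

If some $s_i$ vanishes, take $j=i$. Then $q\le|S|+1$, so $q\le|S|$ by parity. Otherwise, bound the number of odd components between $\gamma_i$ and $\gamma_j$ by \eqref{eq:tough}. This gives
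\[
q\le|S|+3(s_i+s_j)-\kappa\sum_{r=i}^js_r .
\]
If $q>|S|$, then $\sum_{r=i}^js_r$ is multiplied by at least $1+\kappa/3$ each time the interval is enlarged by one on both sides. This sum lies between $1$ and $O(L'^2)$, which is impossible for large $C_0$. So Tutte's condition holds.
\end{proof}

\subsection{Graphs which are not tough: proof of Theorem~\ref{thm:dich}}

Let $\mu$ be a translation invariant probability measure carried by the periodic configurations, and charging each of them. Every edge has probability at least some $p>0$. Write $\partial X$ for the set of edges leaving $X$, and $\mu(\partial X)$ for the expected number of dimers in it.

A tight set is odd, and it is connected since all edges are used. It has $|\partial X|\le1/p$. As faces are bounded, there are finitely many finite connected sets with a given $|\partial X|$, up to translation. So tight sets have bounded diameter. For the same reason, and since $\mu(\partial D)\ge p|\partial D|$, we have $\mu(\partial D)-1\ge c|\partial D|$ for every connected odd set $D$ which is not tight.

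\medskip\noindent\emph{An infinite barrier.}
Let $S$ be finite. Counting the dimers at $S$, we see that $|S|-o(S)$ is at least $c$ times the number of vertices of $S$ having a neighbor outside the tight components of $G-S$. Since $G$ is not tough, the proportion of such vertices can be made arbitrarily small. There are thus arbitrarily large balls, centered at a vertex of $S$, which contain none of them. Translating and passing to the limit, we obtain a nonempty independent set $S$ such that all components of $G-S$ are tight. From now on $D$ denotes such a component.

\medskip\noindent\emph{A periodic partition.}
Fix $n$ much larger than the diameter of tight sets. Start from the partition into singletons. As long as some union of several parts is tight, merge it, and merge likewise each of its translates by $n\ZZ^2$. We end with a periodic partition into tight sets in which no union of several parts is tight.

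For finite $X$, put
\[
q(X)=|S\cap X|-\#\{D:|D\cap X|\text{ is odd}\}.
\]
Let $M$ be periodic, and let $Y$ be a finite union of dimers of $M$. Then $|D\cap Y|$ is odd if and only if $Y$ contains the dimer leaving $D$. In particular $q(Y)=0$.

Each $D$ has odd intersection with exactly one part. Indeed, let $D'$ be the union of the parts which have odd intersection with $D$; it is an odd set. The configuration $M$ pairs the parts, and a pair with exactly one member in $D'$ contains the dimer leaving $D$. So $D'$ is tight, and is a single part.

Now let $xx'$ be an edge joining two parts $X\ni x$ and $X'\ni x'$, and choose $M$ containing it. Then $X-x$ and $X'-x'$ are unions of dimers. Hence $q(X)=-1$ if $x$ lies in a component $D$ with $|D\cap X|$ odd, and $q(X)=1$ otherwise.
\begin{itemize}
\item If $x\in S$ and $x'\in D$, then $xx'$ is the dimer leaving $D$, so $|D\cap X'|$ is odd.
\item If $x,x'\in D$, then $|D\cap X|$ and $|D\cap X'|$ are not both odd. They are not both even, since the dimer leaving $D$ cannot lie both in $X-x$ and in $X'-x'$.
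\end{itemize}
In each case $q(X)=-q(X')$. So $G$ is essentially bipartite.

\medskip\noindent\emph{Several Gibbs measures.}
Replace $n$ by a multiple, so that the two colors are $n\ZZ^2$-invariant and every edge is used on $G_n$. Choose periodically a point in each part. For an edge $e$ between two parts, let $d(e)$ be the vector from the point of the white part to that of the black one, and put $d(e)=0$ for other edges.

The contraction of $G_n$ has a fractional perfect matching with full support, which can be perturbed along a non-contractible cycle. By Birkhoff's theorem, it has two perfect matchings with different values of $\sum_e h\cdot d(e)$, for some $h\in\RR^2$. Both extend to $G_n$.

Multiply $\nu_e$ by $e^{th\cdot d(e)}$. On $G_{jn}$, a local modification of a configuration does not change $\sum_ed(e)$, because the parts are tight. So the limit points as $j\to\infty$ of the modified Boltzmann measures are Gibbs measures for $\nu$. The mean of $h\cdot d$ per unit area is different for $t$ large positive and for $t$ large negative. \qed

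\section{Kasteleyn operator and maximum principle}\label{sec:max}

From now on $G$ is tough. Vertices and faces are identified, periodically, with points of the plane.

\subsection{Kasteleyn matrices}\label{sec:K}

A face of an oriented plane graph is \emph{odd} if it lies on the right of an odd number of its sides. Since $G_1$ has an even number of vertices, $G$ has a periodic orientation in which all faces are odd \cite{Kas,CR}. Set $K_{u,v}=-K_{v,u}=\nu_{uv}$ if $u\to v$, and $K_{u,v}=0$ if $u,v$ are not adjacent. Euler's formula gives the usual \emph{cycle rule}: if all faces in an open disc bounded by edges are odd, then the number of clockwise boundary sides plus the number of vertices in the disc is odd.

Fix a dimer configuration of $G$ and a finite set of vertices, and erase the dimers with both ends in this set. A \emph{Gibbs measure} is a probability measure under which, given the remaining dimers, the erased ones follow the Boltzmann measure of the graph induced on the uncovered vertices. We call \emph{domain} a connected component $\Gamma$ of such a graph.

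Each bounded face of a domain contains an even number of vertices of $G$, so it is odd. The outer face is odd too, by Euler's formula, since $\Gamma$ has an even number of vertices. By \cite{Kas,Ken}, the restriction $K_\Gamma$ of $K$ satisfies $|\Pf K_\Gamma|=\Z(\Gamma)>0$, and the Boltzmann measure of $\Gamma$ is given by \eqref{eq:pf} with $K_\Gamma^{-1}$ in place of $K^{-1}$.

We use logarithmic coordinates $(z,w)=(e^{\zeta_1},e^{\zeta_2})$, with $\zeta\in\CC^2/2\pi i\ZZ^2$. For $v,v'$ in the fundamental domain, let
\[
\Kh(\zeta)_{v,v'}=\sum_{x\in\ZZ^2}K_{v,v'+x}\,e^{\zeta\cdot x},\qquad P(\zeta)=\det\Kh(\zeta)=P(-\zeta).
\]
For $\xi\in\RR^2$, the matrix $-i\Kh(i\xi)$ is Hermitian. A point $\zeta$ of the \emph{spectral curve} $\{P=0\}$ is said to lie \emph{over} $\re\zeta$. It is \emph{real} if $\im\zeta\in\pi\ZZ^2$.

A \emph{solution} is a function $f$ on the vertices with $Kf=0$. A \emph{Bloch solution} of exponent $\zeta$ is a nonzero solution with $\psi_{v+x}=e^{\zeta\cdot x}\psi_v$ for $x\in\ZZ^2$. Equivalently, it is a nonzero vector of $\ker\Kh(\zeta)$.

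\subsection{The maximum principle}

For functions $f,g$ on the vertices, define
\[
\omega_{f,g}(u,v)=\tfrac12K_{u,v}(f_ug_v+f_vg_u)=-\omega_{f,g}(v,u).
\]
The divergence of this flow at $u$ is $\frac12(f_u(Kg)_u+g_u(Kf)_u)$. When it vanishes everywhere, there is a \emph{primitive} $H_{f,g}$ on the faces, unique up to a constant, whose value on the left of $(u,v)$ minus its value on the right is $\omega_{f,g}(u,v)$. We write $H_f=H_{f,f}$.

\begin{prop}\label{prop:max}$\,$
\begin{enumerate}
\item If $f\ne0$ is a real solution, then $H_f$ does not attain its supremum.
\item Let $u$ be a vertex of a domain $\Gamma$, and let $f=K_\Gamma^{-1}(\cdot,u)$, extended by $0$. Then $H_f$ attains its maximum at the faces around $u$.
\end{enumerate}
\end{prop}

In Part 2 we have $f_u=0$ by antisymmetry. So $H_f$ is well defined, and takes a single value around $u$.

\begin{proof}
We prove both parts at once, by contradiction. In Part 1, put $\Gamma=G$. In Part 2, view $H_f$ as a function on the faces of $\Gamma$, and move the point at infinity into a face at $u$. In both cases $\Gamma$ satisfies Tutte's condition and all its faces are odd. Reversing all edges at a vertex keeps the faces odd, so we may assume $f\ge0$.

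\medskip\noindent\emph{Step 1: the plateau.}
Call \emph{zeros} the vertices where $f$ vanishes, and let $\Gamma^+$ be the graph induced on the other vertices. The flow is positive along the oriented edges of $\Gamma^+$, and zero elsewhere. Let $R$ be a component of $\RR^2\setminus\Gamma^+$ containing a face where $H_f$ is maximal. Then $H_f$ is maximal on all faces in $R$, and therefore
\begin{equation}\label{eq:left}
\text{an edge of $\Gamma^+$ bordering $R$ has $R$ on its left, and only there.}
\end{equation}
We have $Kf=0$ at all zeros in $R$. Since the faces in $R$ are odd, \eqref{eq:left} shows that $R$ contains a zero. By connectedness, it contains a zero $s_0$ adjacent to $\Gamma^+$.

In Part 2, let $\Omega=R$. In Part 1, let $\Omega$ be the component of $R\cap\inte\Lambda_r$ containing $s_0$, for large $r$. Call \emph{holes} the bounded components of $\RR^2\setminus\Omega$. A hole is a contractible cell complex with boundary in $\Gamma^+$. By \eqref{eq:left}, the face on the right of each of its edges belongs to the hole. As faces are odd, its numbers of edges and faces have the same parity. By Euler's formula, a hole has an odd number of vertices.

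\medskip\noindent\emph{Step 2: contraction.}
Glue the faces in $\Omega$ along the edges in $\Omega$. This gives a planar surface with an outer boundary circle, and one boundary circle for each hole which is not a point. Contract all boundary edges coming from $\Gamma^+$, and call the resulting multigraph $\Gamma'$. By \eqref{eq:left}, the faces remain odd. If the whole outer circle is contracted, we obtain a sphere, and we declare one face at the resulting vertex to be unbounded. So $\Gamma'$ is a plane multigraph in which the cycle rule holds.

Call \emph{black} the vertices of $\Gamma'$ coming from $\Gamma^+$. There is one for each hole. The others, called \emph{outer}, correspond to the maximal arcs of the outer circle without zeros. Multiply the weight of an edge from a zero to $x\in\Gamma^+$ by $f_x$, and let $K'$ be the resulting matrix on $\Gamma'$.

Let $S$ be the set of zeros in $\Omega$ adjacent to a black vertex; it contains $s_0$. Let $S'$ be the set of zeros on the outer circle adjacent to a black vertex. The equation $Kf=0$ reads
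\begin{equation}\label{eq:rows}
\sum_{b\text{ black}}K'_{s,b}=0\qquad(s\in S).
\end{equation}

Remove from $\Gamma'$ the black vertices and $S\cup S'$. Call \emph{islands} the remaining components which do not meet the outer circle. Call \emph{nodes} the black vertices and the islands of odd cardinality. Holes and islands are components of $\Gamma-(S\cup S')$, and there are at most $\max(1,|S'|)$ outer black vertices. We claim the following.

\begin{lem}\label{lem:hall}
The number of nodes is strictly larger than $|S|$.
\end{lem}

We postpone its proof and conclude.

\medskip\noindent\emph{Step 3: conclusion.}
In Part 2, $S'$ is empty. On the sphere, the unbounded component of the complement of $\Omega$ is a hole like the others. So all nodes are odd components of $\Gamma-S$, and the lemma contradicts Tutte's condition.

In Part 1, the lemma and \eqref{eq:tough} give
\[
|S|\le(1-\kappa)(|S|+|S'|)+|S'|,
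\]
so $|S'|\ge\kappa|S|/2$. The set $S$ at radius $r+1$ contains the set $S\cup S'$ at radius $r$. Hence $|S|$ grows exponentially in $r$, whereas $|S|=O(r^2)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hall}]
Contract each odd island to a point. Let $B$ be the plane bipartite graph formed by the edges between $S$, whose vertices we call \emph{white}, and the nodes. For $T\subset S$, let $B(T)$ be its set of neighbors in $B$. The \emph{excess} of a set of vertices of $B$ is its number of white vertices minus its number of nodes. A set $W$ is \emph{saturated} if it contains a white vertex, the neighbors in $B$ of all its white vertices, and all vertices of $B$ lying in bounded faces of $B[W]$.

For nonempty $T\subset S$, let $\overline T$ be the union of $T\cup B(T)$ and of the vertices of $B$ in bounded faces of $B[T\cup B(T)]$. This is the smallest saturated set containing $T$. Outer black vertices and vertices of $S'$ do not lie in bounded faces. So the added nodes are odd components of $\Gamma$ minus the added white vertices. By Tutte's condition,
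\begin{equation}\label{eq:excess}
\text{the excess of $\overline T$ is at least }|T|-|B(T)|.
\end{equation}

If the lemma fails, the set of all vertices of $B$ is saturated with nonnegative excess. Let $W$ be a minimal set with these two properties. Its excess is zero, since otherwise we could remove a white vertex on the outer face of $B[W]$. By minimality, $\overline T=W$ for every nonempty set $T$ of white vertices of $W$. By \eqref{eq:excess} and Hall's theorem, $B[W]$ has a perfect matching $M$.

Let $W_b\ne\emptyset$ be the set of black vertices of $W$, and let $T_b$ be the set of their partners in $M$. By \eqref{eq:rows}, the square submatrix of $K'$ indexed by $T_b\times W_b$ has zero row sums.

The terms of its determinant are the perfect matchings between $T_b$ and $W_b$. Complete two of them by the remaining edges of $M$, and consider a cycle of their superposition. The vertices of $B$ which it encloses belong to $W$, and are matched with one another. Each of them stands for an odd number of vertices of $\Gamma'$, and the other enclosed vertices form even islands. So the cycle encloses an even number of vertices of $\Gamma'$, and has an odd number of clockwise edges. As in Kasteleyn's theorem, all terms of the determinant then have the same sign. There is at least one term, so the determinant is nonzero. This is a contradiction.
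\end{proof}

\begin{cor}\label{cor:strip}
Let $k\in\RR^2$, and let $f\ne0$ be a real finite sum of Bloch solutions whose exponents lie over $\RR k$. Then $H_f$ cannot have a finite supremum which is approached within a set $\{|k\cdot x|\le C\}$. In particular, if $k=0$, then $H_f$ is unbounded above.
\end{cor}

\begin{proof}
Translate a maximizing sequence of faces to a fixed face. Each Bloch term is multiplied by a factor bounded away from $0$ and $\infty$. A limit point is a nonzero solution whose primitive attains its supremum.
\end{proof}

\section{Dimer model on infinite periodic tough graphs}\label{sec:gibbs}

In this section we use Theorem~\ref{thm:zeros}, which is proved in Section~\ref{sec:zeros}.

\subsection{Inverse of the Kasteleyn operator}

\begin{lem}\label{lem:inv}
Suppose that $P(i\xi_0)=0$. Then $\|\Kh(i\xi)^{-1}\|\le C/|\xi-\xi_0|$ on $\RR^2/2\pi\ZZ^2$, uniformly for weights close to $\nu$.
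\end{lem}

\begin{proof}
It suffices to consider small $\eta=\xi-\xi_0$. The matrix $-i\Kh(i\xi)$ has exactly two small eigenvalues, and the modulus of their product is comparable to $P(i\xi)$. At $\eta=0$ they are of the form $\pm m$ with $m\ge0$. So in general they are $O(m+|\eta|)$. Now $P$ is even in $\eta$ with uniformly positive Hessian, whence $P(i\xi)\ge c(m^2+|\eta|^2)$. So both eigenvalues have modulus at least $c|\eta|$.
\end{proof}

We can thus define an antisymmetric inverse of $K$ by
\begin{equation}\label{eq:Kinv}
K^{-1}_{v,v'+x}=\frac1{(2\pi)^2}\int_{[0,2\pi]^2}\bigl(\Kh(i\xi)^{-1}\bigr)_{v,v'}\,e^{-i\xi\cdot x}\,d\xi .
\end{equation}
It decays exponentially if $P$ has no zero on $\TT^2$. Otherwise, the derivatives of order $j$ of $\Kh^{-1}$ are $O(|\eta|^{-1-j})$. Cutting off smoothly at $|\eta|=1/|x|$ and integrating twice by parts outside, we get
\begin{equation}\label{eq:decay}
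K^{-1}_{v,v'+x}=O(1/|x|).
\end{equation}

\subsection{Free energy and existence of the Gibbs measure}

Let $K_n^{\theta\tau}$, for $\theta,\tau\in\{0,1\}$, be the four Kasteleyn matrices of $G_n$ with periodic or antiperiodic boundary conditions. Their determinants are the products of $P(z,w)$ over $z^n=(-1)^\theta$, $w^n=(-1)^\tau$. Their inverses, when they exist, are the corresponding Riemann sums for \eqref{eq:Kinv}. Each Pfaffian is a signed sum of weights of dimer configurations, and there are signs $\varepsilon_{\theta\tau}$, independent of the weights, such that \cite{CR}
\begin{equation}\label{eq:torus}
\Z_n=\frac12\sum_{\theta,\tau}\varepsilon_{\theta\tau}\Pf K_n^{\theta\tau}.
\end{equation}

Hence $\max|\Pf K_n^{\theta\tau}|\le\Z_n\le2\max|\Pf K_n^{\theta\tau}|$. By Theorem~\ref{thm:zeros}, at most one of the four grids contains a zero of $P$. The other grids stay at distance at least $\pi/n$ from it, and $P$ is comparable to the squared distance to the zero. So their Riemann sums for $\log P$ converge. This proves Part 1 of Theorem~\ref{thm:gibbs}.

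Suppose that $P$ has no zero on $\TT^2$. Differentiate \eqref{eq:torus} with respect to the weights. This expresses $\PP_n(e_1,\dots,e_m)$ as a combination of four expressions of the form \eqref{eq:pf}, with $(K_n^{\theta\tau})^{-1}$ in place of $K^{-1}$. The coefficients $\varepsilon_{\theta\tau}\Pf K_n^{\theta\tau}/2\Z_n$ are bounded and have sum $1$. So $\PP_n$ converges to a Gibbs measure satisfying \eqref{eq:pf}.

In general, the values of $P$ at $(\pm1,\pm1)$ are nonzero polynomials in the weights, since $\Z_1>0$. By Theorem~\ref{thm:zeros}, $\nu$ is therefore a limit of weights for which $P$ has no zero on $\TT^2$. By Lemma~\ref{lem:inv} and dominated convergence, \eqref{eq:pf} passes to the limit. So for all weights, \eqref{eq:pf} defines a translation invariant Gibbs measure $\PP$.

\subsection{Uniqueness among periodic measures}

\begin{prop}\label{prop:per}
Every $2\ZZ^2$-invariant Gibbs measure $\mu$ is equal to $\PP$. In particular, $\PP_n$ converges to $\PP$.
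\end{prop}

\begin{proof}
Let $L,L'$ be as in Lemma~\ref{lem:glue}, and condition on the dimers having an end outside $\Lambda_{L'}$. By that lemma, every pattern of dimers touching $\inte\Lambda_L$ which occurs in some configuration of $G$ can be completed; the parity condition is automatic. The total weight of its completions is $e^{O(L\log L)}$. Hence, for every $\Phi\ge0$ depending only on these dimers,
\begin{equation}\label{eq:compare}
\mu(\Phi)\le e^{CL\log L}\,\PP(\Phi).
\end{equation}

Fix a set $E=\{e_1,\dots,e_m\}$ of disjoint edges. Let $\ell$ be an even integer of order $L^{1/4}$, and let $X$ be the set of $x\in\ell\ZZ^2$ with $E+x\subset\inte\Lambda_L$. Then $|X|$ is of order $L^{3/2}$. Take numbers $\sigma_{x,i}=\pm\varepsilon$, with $\varepsilon$ small. Let $V$ be the antisymmetric matrix equal to $\sigma_{x,i}K$ on the edge $e_i+x$, and zero elsewhere. By \eqref{eq:pf} and the minor expansion of Pfaffians,
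\[
\PP\Bigl(\prod_{x,i}(1+\sigma_{x,i}\mathbf 1_{e_i+x})\Bigr)^2=\det(I+VK^{-1}),
\]
where matrices are restricted to the ends of these edges.

Write $K^{-1}=A_0+A_1$, where $A_0$ is the block diagonal part, with one block for each $x$. Let $B=(I+VA_0)^{-1}VA_1$. Then $\operatorname{tr}B=0$. By \eqref{eq:decay}, the Hilbert--Schmidt norm satisfies $\|B\|^2=O(|X|\ell^{-2}\log L)=o(|X|)$. Since $|\det(I+B)|\le\exp(\re\operatorname{tr}B+\frac12\|B\|^2)$, we obtain, uniformly in $\sigma$,
\[
\PP\Bigl(\prod_{x,i}(1+\sigma_{x,i}\mathbf 1_{e_i+x})\Bigr)\le e^{o(|X|)}\prod_x\PP\Bigl(\prod_i(1+\sigma_{x,i}\mathbf 1_{e_i})\Bigr).
\]

Fix $t=\pm\varepsilon^m$. Average this inequality, independently for each $x$, over all signs such that $\prod_i\sigma_{x,i}=t$. Each product over $i$ averages to $1+t\mathbf 1_{E+x}$. By Jensen's inequality and \eqref{eq:compare},
\[
|X|\,\mu(E)\log(1+t)\le\log\mu\Bigl(\prod_x(1+t\mathbf 1_{E+x})\Bigr)\le|X|\log\bigl(1+t\PP(E)\bigr)+o(|X|).
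\]
Let $L\to\infty$, and then $t\to0$ from both sides. This gives $\mu(E)=\PP(E)$. Finally, all limit points of $\PP_n$ are translation invariant Gibbs measures.
\end{proof}

\subsection{Arbitrary boundary conditions}

\begin{lem}\label{lem:apriori}
There is $C$ such that $|K_\Gamma^{-1}(x,u)|\le Ce^{C|x-u|}$ whenever the domain $\Gamma$ contains a large enough ball, depending on $x$ and $u$.
\end{lem}

\begin{proof}
We have $|K_\Gamma^{-1}(x,u)|\le\Z(\Gamma-x-u)/\Z(\Gamma)$. Translate $x$ into the fundamental domain, and take $L=2$ in Lemma~\ref{lem:glue}.

Suppose that $u\notin\Lambda_{L'}$, and let $x'$ be a neighbor of $x$. By \eqref{eq:tough} and Tutte's theorem, $G-x'$ has a perfect matching. Gluing it into a configuration of $\Gamma-x-u$ gives a configuration of $\Gamma-x'-u$, and changes only edges in a bounded region. Hence $\Z(\Gamma-x-u)\le C\Z(\Gamma-x'-u)$.

If $u\in\Lambda_{L'}$, we glue in a configuration of $G$, using the radius $L'+1$ instead of $L$. This gives $\Z(\Gamma-x-u)\le C\Z(\Gamma)$. The lemma follows by moving $x$ along a shortest path to $u$.
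\end{proof}

Let $\mathcal A$ be the set of pointwise limits of $K_\Gamma^{-1}$ along sequences of domains exhausting $G$. It is invariant under translations. Each $A\in\mathcal A$ is antisymmetric and satisfies $KA=I$, the bound of Lemma~\ref{lem:apriori}, and the conclusion of Part 2 of Proposition~\ref{prop:max}.

The \emph{dual ball} of a norm $N$ on $\RR^2$ is $\{k:k\cdot x\le N(x)\text{ for all }x\}$. The next statement is proved in Section~\ref{sec:growth}.

\begin{prop}\label{prop:growth}
There is a nonempty compact convex set $\Pi=-\Pi$ with the following properties.
\begin{enumerate}
\item All points of the spectral curve over $\Pi$ are real.
\item Let $N$ be a norm, $C^1$ away from $0$, whose dual ball contains $\Pi$ in its interior. Then $|A(x,u)|\le C_Ne^{N(x-u)}$ for all $A\in\mathcal A$ and all $x,u$.
\end{enumerate}
\end{prop}

\begin{proof}[End of the proof of Theorem~\ref{thm:gibbs}]
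Let $A\in\mathcal A$ and $D=A-K^{-1}$. We show that $D(v+x,v'+x)$ is $2\ZZ^2$-periodic in $x$.

Let $\chi$ be a smooth function on $\RR^2/2\pi\ZZ^2$ vanishing near $\pi\ZZ^2$. Choose a smooth $\chi_1$, equal to $1$ near $\pi\ZZ^2$, with $\chi\chi_1=0$. By Part 1 of Proposition~\ref{prop:growth} and compactness, we can choose $N$ as in Part 2 so that $\chi_1(\im(\zeta+\zeta'))=1$ for all points $\zeta,\zeta'$ of the curve over the dual ball of $N$.

Consider the convolution algebra $\mathcal B=\ell^1(\ZZ^2\times\ZZ^2,e^{N(x-x')})$. It acts, by translation of the two variables, on the kernels which are $O(e^{N(v-v')})$. Let $\mathcal I$ be the closed ideal of elements annihilating $D$. Since $D$ is a solution in each variable, $\mathcal I$ contains the polynomial $P$ in either variable.

The characters of $\mathcal B$ are the maps $(x,x')\mapsto e^{\zeta\cdot x+\zeta'\cdot x'}$, with $\re\zeta=-\re\zeta'$ in the dual ball. For those which vanish on $\mathcal I$, both $\zeta$ and $\zeta'$ lie on the curve. View $\chi$ and $\chi_1$ as elements of $\mathcal B$, by placing their Fourier coefficients on the diagonal $x=x'$. Every character of $\mathcal B/\mathcal I$ takes the value $1$ at $\chi_1$. So $\chi_1$ is invertible in this Banach algebra, and $\chi\in\mathcal I$.

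The Fourier transform of the bounded function $x\mapsto D(v+x,v'+x)$ is thus supported in $\pi\ZZ^2$, which proves periodicity.

Every sequence of domains exhausting $G$ has a subsequence along which $K_\Gamma^{-1}$ converges. The Boltzmann measures then converge to a $2\ZZ^2$-invariant Gibbs measure, which is $\PP$ by Proposition~\ref{prop:per}. So they converge to $\PP$ uniformly in the boundary conditions. On a fixed finite set of edges, any Gibbs measure is a mixture of Boltzmann measures of arbitrarily large domains, and is therefore equal to $\PP$.
\end{proof}

\section{Characteristic polynomial and growth of solutions}\label{sec:curve}

We use the following remark. If a divergence-free flow is multiplied by $e^{\zeta\cdot x}$ under each translation $x$, with $\zeta\ne0$, then it has a primitive with the same property. Indeed, $H(F+x)-e^{\zeta\cdot x}H(F)$ does not depend on $F$, and it vanishes after adding a suitable constant to $H$.

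\subsection{Zeros on the unit torus: proof of Theorem~\ref{thm:zeros}}\label{sec:zeros}

Let $\Xi=\{\xi\in\RR^2/2\pi\ZZ^2:P(i\xi)=0\}$, and suppose that $\Xi\neq\emptyset$. For $\psi\in\ker\Kh(i\xi)$, the flow $\omega_{\psi,\bar\psi}$ is real and periodic. Define its \emph{drift}
\[
s(\psi)=\sum_{uv}\omega_{\psi,\bar\psi}(u,v)\,(v-u)\in\RR^2,
\]
where the sum is over edges modulo translations. The primitive of a periodic divergence-free flow is periodic exactly when the drift vanishes. Differentiating $\Kh$ gives
\begin{equation}\label{eq:deriv}
\Bigl\langle\psi,\frac{d}{dt}\Big|_{t=0}\bigl(-i\Kh(i\xi+it\eta)\bigr)\psi\Bigr\rangle=2\,\eta\cdot s(\psi).
\end{equation}

Let $V_\xi$ be the real kernel of $\Kh(i\xi)$ if $\xi\in\pi\ZZ^2$, and the complex kernel otherwise. Define the cone $\mathcal C_\xi=s(V_\xi\setminus\{0\})=\mathcal C_{-\xi}$. We claim that
\begin{equation}\label{eq:cones}
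0\notin\mathcal C_{\xi_1}+\dots+\mathcal C_{\xi_j}\quad\text{if $j\ge1$ and the pairs $\pm\xi_1,\dots,\pm\xi_j$ are distinct.}
\end{equation}
Indeed, take nonzero $\psi_l\in V_{\xi_l}$, and put $f=\sum_l\re\psi_l\ne0$. The periodic part of $\omega_{f,f}$ is $\sum_lc_l\,\omega_{\psi_l,\bar\psi_l}$, where $c_l=1$ at real points and $c_l=\frac12$ elsewhere. The other terms have bounded primitives, by the remark above. By Corollary~\ref{cor:strip}, $H_f$ is unbounded, so $\sum_lc_ls(\psi_l)\ne0$. This proves \eqref{eq:cones}.

On the other hand, some nonempty sum of elements of the cones vanishes. To see this, consider the drifts of all unit vectors of all complex kernels; they form a compact set. If its convex hull avoided $0$, there would be $\eta\in\ZZ^2$ with $\eta\cdot s>0$ on it. Follow the closed loop $t\mapsto\xi+t\eta$ through a point of $\Xi$. By \eqref{eq:deriv}, the number of positive eigenvalues of $-i\Kh$ would increase strictly at each visit to $\Xi$, and be constant elsewhere. This is impossible. Since $s(\psi)=s(\re\psi)+s(\im\psi)$ at real points, the assertion follows.

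By \eqref{eq:cones}, some cone $\mathcal C_{\xi_0}$ is therefore not convex. Now the image of the unit sphere by a pair of Hermitian forms is convex, by the Toeplitz--Hausdorff theorem. The same holds for a pair of real quadratic forms in dimension at least $3$ \cite{Bri}. So $\xi_0\in\pi\ZZ^2$ and $\dim V_{\xi_0}=2$.

The image by $s$ of the unit circle of $V_{\xi_0}$ is a possibly degenerate ellipse avoiding $0$. Its cone is not convex, so the ellipse is nondegenerate and surrounds $0$. Thus $\mathcal C_{\xi_0}=\RR^2\setminus\{0\}$, and \eqref{eq:cones} gives $\Xi=\{\xi_0\}$.

Moreover, the form $\eta\cdot s$ on $V_{\xi_0}$ has negative determinant for every $\eta\ne0$. By \eqref{eq:deriv},
\[
P(i\xi_0+i\eta)=\alpha\det(\eta\cdot s)+O(|\eta|^3),\qquad\alpha\ne0,
\]
so the Hessian is definite. Finally, whether $\Xi$ is empty or not, $P$ has constant sign outside $\Xi$. This sign is positive, because $P$ is the square of a real Pfaffian at real points. \qed

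\subsection{Exponentially growing solutions}

Fix $k\ne0$. For $0<\delta\le|k|/2$ and a function $\varphi$ on the vertices, let
\[
m^\varphi_\delta(x)=\sup_v|\varphi_v|\,e^{-k\cdot v-\delta|x-v|},\qquad m^\varphi=m^\varphi_{|k|/2}\le m_\delta^\varphi .
\]
Let $\varphi,g$ be real solutions with $m^\varphi,m^g$ finite. Summing the flow along rays in the direction $-k$ gives a primitive such that
\begin{equation}\label{eq:normal}
|H_{\varphi,g}(F)|\le C\,m^\varphi(F)\,m^g(F)\,e^{2k\cdot F}.
\end{equation}
It is the only such primitive, and we always use it. By dominated convergence, it is continuous under pointwise limits along which $m^\varphi(0)$ and $m^g(0)$ stay bounded. We put $r_\varphi(F)=-H_\varphi(F)e^{-2k\cdot F}$.

A real solution $\varphi\ne0$ is \emph{$k$-admissible} if $\varphi_v=O(e^{k\cdot v})$ and $H_\varphi\le0$. Then $r_\varphi>0$, by Proposition~\ref{prop:max}. Moreover,
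\begin{equation}\label{eq:below}
\inf r_\varphi>0\quad\text{if $\varphi$ is $k$-admissible and is a finite sum of Bloch solutions over $k$.}
\end{equation}
Otherwise a limit of the functions $e^{-k\cdot x}\varphi_{\cdot+x}$ would be a nonzero solution whose primitive attains its supremum $0$.

A \emph{rescaled translate} of $g$ is a function $\lambda g_{\cdot+x}$, with $\lambda>0$ and $x\in\ZZ^2$. The next lemma is a discrete form of the sliding method for elliptic equations.

\begin{lem}\label{lem:slide}
Let $\varphi$ and $g\ne0$ be real solutions with $m^\varphi,m^g$ finite and $H_\varphi<0$. Let $\mathcal F$ be a set of faces such that $(m^\varphi)^2+(m^g)^2\le Cr_\varphi$ on $\mathcal F$, and $H_{\varphi,g}=H_g=0$ outside $\mathcal F$. Then some nonzero limit $g'$ of rescaled translates of $g$ satisfies $H_{g'}\le0$. The translations can be chosen to send faces of $\mathcal F$ to a fixed face.
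\end{lem}

\begin{proof}
If $H_{\varphi+tg}\le0$ for all $t>0$, then $H_g\le0$. Otherwise, let $t_*$ be the infimum of the $t>0$ for which this fails, so that $H_{\varphi+t_*g}\le0$. There are $t_j\to t_*$ and faces $F_j\in\mathcal F$ with $H_{\varphi+t_jg}(F_j)>0$.

Translate $F_j$ to a fixed face $F$, and divide $\varphi$ and $g$ by $|H_\varphi(F_j)|^{1/2}$. By hypothesis, we can extract limits $\varphi',g'$. They satisfy $H_{\varphi'}\le0$ and $H_{\varphi'}(F)=-1$. Also $H_{\varphi'+t_*g'}\le0$, with equality at $F$. By Proposition~\ref{prop:max}, $\varphi'+t_*g'=0$. So $g'$ is a nonzero multiple of $\varphi'$.
\end{proof}

\begin{lem}\label{lem:adm}
Suppose that there is a $k$-admissible solution $\varphi$. Then the curve has a point over $k$, and $H_{\re\psi}\le0$ for every Bloch solution $\psi$ with exponent over $k$.
\end{lem}

\begin{proof}
The Fourier transform of the bounded function $\varphi_ve^{-k\cdot v}$ is supported in the \emph{fiber} $\{\xi:P(k+i\xi)=0\}$. So the fiber is nonempty. If it is finite, then $\varphi$ is a finite sum of Bloch solutions. We drop $\varphi$ from the notations $r_\varphi$ and $m_\delta^\varphi$.

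\medskip\noindent\underline{\emph{Case 1:}} \emph{$\inf r/m_\delta^2>0$ for every $\delta$.}
Since $m_\delta(F)\ge ce^{-\delta|F|}$, the function $r$ decays more slowly than any exponential. So $r(F)e^{\delta|F|}$ attains its minimum at some face $F_\delta$, and
\[
r(F)\ge r(F_\delta)\,e^{-\delta|F-F_\delta|}.
\]
Translate $F_\delta$ to a fixed face, rescale so that $r=1$ there, and let $\delta\to0$. We obtain a solution $\varphi'$ with $r_{\varphi'}\ge1$ and $(m^{\varphi'})^2\le Cr_{\varphi'}$.

Apply Lemma~\ref{lem:slide} to $\varphi'$ and $g=\re\psi$, which we may assume nonzero, taking all faces for $\mathcal F$. The resulting $g'$ is $\re(\lambda\psi)$, where $\lambda/|\lambda|$ lies in the closed group generated by the phases of the multipliers of $\psi$. So $g$ is in turn a limit of rescaled translates of $g'$, and $H_g\le0$.

\medskip\noindent\underline{\emph{Case 2:}} \emph{$\inf r/m_\delta^2=0$ for some $\delta$, and hence for all small $\delta$.}
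We construct another $k$-admissible solution, which falls under Case 1.

Take faces $F_j$ with $r(F_j)/m_\delta(F_j)^2\to0$, and vertices $v_j$ realizing the supremum in $m_\delta(F_j)$. For all $x$,
\[
m_\delta(x)\le|\varphi_{v_j}|\,e^{-k\cdot v_j}\,e^{\delta(|x-F_j|-|v_j-F_j|)}.
\]
Translate $v_j$ to a fixed vertex, divide by $|\varphi_{v_j}|$, and extract a nonzero limit $\varphi'$. The distance $|v_j-F_j|$ tends to infinity, since otherwise $H_{\varphi'}$ would attain its supremum $0$. Hence, along a subsequence, the last exponent converges to an affine function of slope $\delta$. By \eqref{eq:normal}, $\varphi'$ is $k'$-admissible for some $k'$ with $|k'-k|=\delta$.

We claim that the fiber over $k'$ is finite when $\delta$ is small. If an irreducible factor of $P$ has infinitely many zeros over a point $h$, its zero set is invariant under $\zeta\mapsto2h-\bar\zeta$. If this happens for two points $h$, the zero set is invariant under a real translation. The factor is then a \emph{binomial} $e^{n\cdot\zeta}-\lambda$, with $n\in\ZZ^2$ primitive, and its zeros lie over a line. So over all but finitely many points, the fiber consists of a finite set and of circles coming from binomials with the same $n$. For small $\delta$, this applies to $k'$.

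Suppose that there is such a circle, given by $e^{n\cdot\zeta}=\lambda$. By Theorem~\ref{thm:zeros}, $k'\cdot n=\log|\lambda|\ne0$. Since $\xi\cdot n$ takes finitely many values on the fiber, $\varphi'_ve^{-k'\cdot v}$ is a trigonometric polynomial along each line $v+\ZZ n$. As in \eqref{eq:below}, the function $r_{\varphi'}$, defined with $k'$, is bounded below on each strip parallel to $n$.

On $\{e^{n\cdot\zeta}=\lambda\}$, $\Kh$ is a singular matrix of Laurent polynomials in one variable, so it has a nonzero polynomial kernel vector. This gives a real solution $g\ne0$ which is $O(e^{k'\cdot v})$ and is supported in a strip parallel to $n$. The primitives $H_g$ and $H_{\varphi',g}$ are constant on each side of a wider strip. They vanish there, because they are $O(e^{2k'\cdot F})$. Lemma~\ref{lem:slide} yields a nonzero solution $g'$, supported in a strip, with $H_{g'}\le0$. But $H_{g'}$ vanishes away from the strip, which contradicts Proposition~\ref{prop:max}. The claim is proved.

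So $\varphi'$ is a finite sum of Bloch solutions, and falls under Case 1 by \eqref{eq:below}. Hence $H_{\re\psi}\le0$ for all Bloch solutions $\psi$ over $k'$. Choose one with $|\psi|\le1$ on the fundamental domain and $\psi=1$ at one of its vertices, and let $\delta\to0$. In the limit, $\re\psi$ is $k$-admissible. It falls under Case 1 by \eqref{eq:below}.
\end{proof}

\begin{lem}\label{lem:nonreal}
Let $\zeta$ be a non-real point of the spectral curve. There is a Bloch solution $\psi$, of exponent $\zeta$ or $-\zeta$, such that $H_{\re\psi}$ takes a positive value.
\end{lem}

\begin{proof}
By Theorem~\ref{thm:zeros}, $k=\re\zeta\ne0$. Suppose that the statement is false. Take Bloch solutions $\psi,\psi'$ of exponents $\zeta,-\zeta$, and put $f=\re\psi+\re(\lambda\psi')$, with $\lambda\in\CC^*$. The mixed term of $\omega_{f,f}$ is
\[
\re(\lambda\,\omega_{\psi,\psi'})+\re(\bar\lambda\,\omega_{\psi,\bar\psi'}).
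\]
The second flow has a bounded primitive, since $\zeta$ is not real. The first one is periodic, so its primitive is $h(\lambda)\cdot x+O(1)$, where $h:\CC\to\RR^2$ is real linear. Choose $\lambda\ne0$ such that $h(\lambda)\in\RR k$. By \eqref{eq:below},
\[
H_f(F)\le-c\,(e^{2k\cdot F}+e^{-2k\cdot F})+C|k\cdot F|+C .
\]
This contradicts Corollary~\ref{cor:strip}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:growth}}\label{sec:growth}

Let $\mathcal E$ be the set of $k\ne0$ for which there are both a $k$-admissible and a $(-k)$-admissible solution. Let $\Pi$ be the convex hull of $\mathcal E\cup\{0\}$.

\medskip\noindent\underline{\emph{Compactness and proof of Part 1.}}
If $\mathcal E$ is empty, this is Theorem~\ref{thm:zeros}. So let $k\in\mathcal E$. By Lemmas~\ref{lem:adm} and~\ref{lem:nonreal}, all points of the curve over $\pm k$ are real, and there are admissible real Bloch solutions over $k$ and over $-k$.

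We first show that all points over $tk$ are real, for $0<t<1$. If not, Lemma~\ref{lem:nonreal} gives, after possibly changing $k$ into $-k$, a Bloch solution over $tk$ whose real part $f$ has $H_f>0$ somewhere. Let $\varphi$ be a $k$-admissible real Bloch solution. For small $\varepsilon>0$, the primitive
\[
H_{\varepsilon\varphi+f}=\varepsilon^2H_\varphi+2\varepsilon H_{\varphi,f}+H_f\le-c\,\varepsilon^2e^{2k\cdot F}+C\varepsilon\, e^{(1+t)k\cdot F}+Ce^{2tk\cdot F}
\]
takes a positive value. The bound tends to $-\infty$ as $k\cdot F\to+\infty$, and to $0$ as $k\cdot F\to-\infty$. This contradicts Corollary~\ref{cor:strip}.

Let $\ell$ be a nonzero real linear form. We use the following observation twice.
\begin{itemize}
\item[$(*)$] If $\ell(\zeta)$ is constant on a local branch of the curve through $\zeta_0$, then the curve contains a complex line. It then has non-real points over every point of the line $\re\zeta_0+\ker\ell$.
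\end{itemize}

Next, there is no point over the open segment $(-k,k)$. Indeed, let $\zeta_0$ be one, and take $\ell$ with $\ell(k)=0$. On a branch through $\zeta_0$, the harmonic function $\ell(\re\zeta)$ vanishes on an arc through $\zeta_0$. Near $\zeta_0$ this arc lies over $(-k,k)$, so it consists of real points. Hence $\ell(\zeta)$ is constant on the arc, and therefore on the branch. This contradicts $(*)$.

The \emph{amoeba} is the image of the curve under $\re$. It is closed, and the components of its complement are convex \cite[Chapter 6]{GKZ}. We have shown that $0$ lies in such a component $\mathcal O=-\mathcal O$, and that $\mathcal E\subset\partial\mathcal O$.

Suppose that $\partial\mathcal O$ contains a segment, on which a form $\ell$ is constant. At a point of the curve over the interior of this segment, the harmonic function $\ell(\re\zeta)$ has a local extremum. So $\ell(\zeta)$ is constant on a branch. By $(*)$, the line containing the segment does not meet $\mathcal E$.

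It follows that $\mathcal O$ is not a strip, so it is bounded. It also follows that $\Pi\subset\mathcal O\cup\mathcal E$, which proves Part 1. Finally, $\mathcal E$ is closed, as we see by taking limits of normalized admissible Bloch solutions. So $\Pi$ is compact.

\medskip\noindent\underline{\emph{Proof of Part 2.}}
Suppose that $|A(x,u)|e^{-N(x-u)}$ is unbounded, and put $\theta(\rho)=\rho+\varepsilon\rho^2$. By Lemma~\ref{lem:apriori}, the supremum of $|A(x,u)|e^{-\theta(N(x-u))}$ over $A,x,u$ is finite. It tends to infinity as $\varepsilon\to0$. Choose $A,x,u$ realizing at least half of it, with $x$ in the fundamental domain, and put $\rho=N(x-u)$.

By Lemma~\ref{lem:apriori} again, $\rho\to\infty$ and $\varepsilon\rho$ stays bounded. Along a subsequence, $x$ is fixed, $\theta'(\rho)\to t\ge1$, and $(x-u)/\rho\to y$. Let $k=t\nabla N(y)$. Since $k\cdot y=t\ge N(y)$, the vector $k$ is not in the interior of the dual ball of $N$.

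The function $f=A(\cdot,u)/|A(x,u)|$ satisfies
\[
|f_v|\le2\exp\bigl(\theta(N(v-u))-\theta(\rho)\bigr),
\]
and this bound converges to $2e^{k\cdot(v-x)}$. Normalize $H_f$ to vanish around $u$. By Part 2 of Proposition~\ref{prop:max}, $H_f\le0$.

For a fixed face $F$, sum the flow along a dual path following the segment from $u$ to $F$. On the relevant range we have $1\le\theta'\le t+1$ for small $\varepsilon$. The sum is thus dominated by a geometric series, and
\[
|H_f(F)|\le C\exp\bigl(2\theta(N(F-u))-2\theta(\rho)\bigr),
\]
with $C$ independent of $F$. So every limit point of $f$ is a $k$-admissible solution.

Since $A$ is antisymmetric, exchanging the roles of $x$ and $u$ gives a $(-k)$-admissible solution. Hence $k\in\mathcal E\subset\Pi$, which contradicts the choice of $N$. \qed

\end{document}
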